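\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate,1]{label=(\alph*)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{pa}[thm]{}
\newtheorem{defn}[thm]{Definition}
\newenvironment{assumption}{\begin{quote}\itshape}{\end{quote}}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Syl}{Syl}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Sp}{Sp}
\newcommand{\bG}{\mathbf{G}}\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}\newcommand{\bH}{\mathbf{H}}
\newcommand{\bC}{\mathbf{C}}\newcommand{\Alt}{\mathfrak{A}}

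\title{Brauer's $k(B)$-Conjecture for Principal $2$-Blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brauer's $k(B)$-conjecture predicts that the principal $2$-block of a finite
group $G$ has at most $|P|$ ordinary irreducible characters, where $P$ is a
Sylow $2$-subgroup of $G$. We prove this for all finite groups and show that
equality forces $P$ to be abelian. The main step bounds the class number of
an arbitrary group extension in terms of its subextensions of odd degree.

\smallskip
\noindent\emph{MSC 2020:} 20C20, 20C33, 20E45.
\end{abstract}

\section{Introduction}

\begin{pa}
Let $B$ be an $\ell$-block of a finite group $G$, with defect group $D$, and
let $k(B)$ be the number of its ordinary irreducible characters. When $B$ is
the principal $2$-block $B_0(G)$ the group $D$ is a Sylow $2$-subgroup.
Schaeffer Fry--Taylor \cite{SFT18} showed that the Galois action on the
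odd-degree characters of $B_0(G)$ detects whether $N_G(D)$ has a normal
$2$-complement. Since then the Galois--McKay conjecture \cite{RSF25} and the
Alperin--McKay conjecture \cite{Ruh25} have both been proved for $\ell=2$.
All these results concern characters of height zero. The basic prediction
relating $D$ to \emph{all} the characters of $B$, which is Problem 20 of
\cite{Bra63}, is still open.
\end{pa}

\begin{conj}[Brauer]\label{conj}
For every block $B$ with defect group $D$ we have $k(B)\leqslant|D|$.
\end{conj}

\begin{pa}
The classical general bound is $k(B)\leqslant|D|^2/4+1$, due to Brauer--Feit
\cite{BF59}. For $\ell$-solvable groups Nagao \cite{Nag62} reduced
Conjecture~\ref{conj} to the coprime $k(GV)$-problem, whose solution was
completed in \cite{GMRS04}. Robinson \cite{Rob04} showed that for these
groups the inequality is strict when $D$ is nonabelian. Many particular
defect groups are treated in \cite{Sam14}, and Malle \cite{Mal18} showed that
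quasisimple groups give no minimal counterexample when $\ell\geqslant5$.

However, no reduction to simple groups has been available, see
\cite[\S4.2]{Mor26}. One obstacle is the case where $O_\ell(G)$ contains its
own centraliser. This leads to the non-coprime $k(GV)$-problem studied in
\cite{GT05,Kel06,GM13}. The recently announced proof of Alperin's weight
conjecture \cite{OAI26} does not remove this obstacle, since such a group is
already $\ell$-local. We remove it for $\ell=2$ and obtain the following.
\end{pa}

\begin{thm}\label{thm:A}
If $G$ is a finite group and $P\in\Syl_2(G)$ then
$k(B_0(G))\leqslant|P|$. The inequality is strict if $P$ is nonabelian.
\end{thm}

\begin{pa}
Write $k(G)$ for the number of conjugacy classes of $G$. The next statement
is the case of Theorem~\ref{thm:A} just mentioned, and it has to be proved
first. It gives $k(V\rtimes H)\leqslant|V||H|_2$ for every finite group $H$
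and every finite faithful $\mathbb F_2H$-module $V$.
\end{pa}

\begin{thm}\label{thm:B}
If $C_G(O_2(G))\leqslant O_2(G)$ then $k(G)\leqslant|G|_2$. The inequality is
strict if the Sylow $2$-subgroups of $G$ are nonabelian.
\end{thm}

\begin{pa}
Our proof does not analyse linear groups. Instead we show that, for counting
conjugacy classes, every finite group behaves as if it had a Hall
$2'$-subgroup.
\end{pa}

\begin{thm}\label{thm:C}
For any finite group $G$ and any $N\lhd G$ there is a subgroup
$N\leqslant H\leqslant G$ with $|H:N|$ odd such that
$k(G)\leqslant|G:N|_2\,k(H)$. If $G/N$ is not solvable then $H$ can be chosen
so that $k(G)\leqslant|G:N|_2\,k(H)/\sqrt3$.
\end{thm}

\begin{pa}
The proofs depend on the classification of finite simple groups but not on
\cite{OAI26}. We do not settle Conjecture~\ref{conj} for non-principal
$2$-blocks or for odd primes.

Section~\ref{sec:count} contains the counting arguments. In
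Section~\ref{sec:red} we reduce all three theorems to two inequalities for
each simple group, see Definition~\ref{def:good}. Sections~\ref{sec:easy}
and~\ref{sec:small} treat the groups for which elementary estimates suffice.
Section~\ref{sec:gen} expresses the problem for groups of Lie type in odd
characteristic in terms of maximal tori, and
Sections~\ref{sec:A}--\ref{sec:exc} evaluate the resulting sums.
\end{pa}

\section{Counting Classes Over a Normal Subgroup}\label{sec:count}

\begin{pa}
If $X$ acts on a set $\Omega$ then $\Omega^X$ denotes the fixed points and
$\Omega/X$ a set of orbit representatives. The following facts are standard.
For (a) and (b) see \cite{Gal70}. Part (c) follows from the orbit counting
lemma and Brauer's permutation lemma, and such counts are used throughout the
work on the $k(GV)$-problem, see for instance \cite{Kel06}.
\end{pa}

\begin{lem}\label{lem:gal}
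Let $G$ be a finite group, $H\leqslant G$ and $N\lhd G$.
\begin{enumerate}
\item We have $k(H)\leqslant|G:H|k(G)$ and $k(G)\leqslant|G:H|k(H)$.
\item If $\mathcal X\subseteq\Irr(N)$ is $G$-stable then the number of
irreducible characters of $G$ over $\mathcal X$ is at most
$\sum_{\theta\in\mathcal X}k(G_\theta/N)/|G:G_\theta|
\leqslant|\mathcal X|\,k(G/N)$.
\item For $x\in G$, the number of $N$-classes in $xN$, the number of
$x$-stable classes of $N$, and $|\Irr(N)^x|$ are all equal. Hence
$k(G)\leqslant\sum_x|\Irr(N)^x|$, where $x$ runs over representatives of the
classes of $G/N$.
\end{enumerate}
\end{lem}

\begin{defn}
For $N\lhd G$ let $M(G,N)$ be the largest value of $k(H)$, where
$N\leqslant H\leqslant G$ and $|H:N|$ is odd. For a finite group $A$ let
$\mu(A)$ be the supremum of $k(G)/M(G,N)$ over all finite groups $N\lhd G$
with $G/N\cong A$.
\end{defn}

\begin{lem}\label{lem:mu}
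We have $\mu(A)\leqslant k(A)$, and $\mu(A)\leqslant1$ if $|A|$ is odd.
Moreover, let $B\leqslant A$.
\begin{enumerate}
\item We have $\mu(A)\leqslant|A:B|\mu(B)$.
\item If $B\lhd A$ then $\mu(A)\leqslant k(A/B)\mu(B)$.
\item If $B\lhd A$ then $\mu(A)\leqslant\mu(A/B)\max_H\mu(H)$, where
$B\leqslant H\leqslant A$ and $|H:B|$ is odd.
\end{enumerate}
\end{lem}

\begin{proof}
For (c), apply the definition first to the preimage of $B$ in $G$, and then
to $N$ inside the subgroup so obtained. The rest follows from the definition
and Lemma~\ref{lem:gal}.
\end{proof}

\begin{lem}\label{lem:tools}
Let $A=G/N$.
\begin{enumerate}
\item If $C\leqslant A$ is cyclic of odd order then
$|\Irr(N)^C|\leqslant M(G,N)/|C|$. Consequently
$\mu(A)\leqslant\sum_x1/o(x)_{2'}$, where $x$ runs over representatives of
the classes of $A$.
\item Assume $K_1,\dots,K_r\leqslant A$ have odd order and
$u_i\in N_A(K_i)$. If every class of $A$ meets some coset $u_iK_i$ then
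$\mu(A)\leqslant r$.
\item Assume $A$ is almost simple and its socle $S$ has an element of odd
order $m$. If each non-identity element of $A$ fixes a proportion at most $f$
of every faithful transitive $A$-set then
$\mu(A)\leqslant1+k(A)(f+1/m)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Each member of $\Irr(N)^C$ has $|C|$ extensions to the preimage of $C$.
Now use Lemma~\ref{lem:gal}(c), taking $C$ to be generated by the odd part of
$x$.

(b) Let $H_i$ be the preimage of $K_i$. By Lemma~\ref{lem:gal}(c) the
preimage of $u_iK_i$ is a union of at most $k(H_i)$ orbits under conjugation
by $H_i$.

(c) An $A$-orbit on $\Irr(N)$ is either faithful or contained in
$\Irr(N)^S$. Thus $|\Irr(N)^x|\leqslant fk(N)+M(G,N)/m$ for $x\neq1$, and
Lemma~\ref{lem:gal}(c) applies.
\end{proof}

\section{Passing From Finite Groups to Simple Groups}\label{sec:red}

\begin{assumption}
From now on $S$ denotes a finite nonabelian simple group.
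\end{assumption}

\begin{pa}
Let $Q\in\Syl_2(S)$. The subgroup $SC_{\Aut(S)}(Q)$ is normal in $\Aut(S)$
and independent of $Q$. We define $I(S)\lhd\Aut(S)$ by
\[
I(S)/S=O_{2'}\bigl(SC_{\Aut(S)}(Q)/S\bigr)
\]
and put $b(S)=|\Aut(S):I(S)|_{2'}$. Let $m(S)$ be the least power of $2$ with
$k(B_0(S))\leqslant m(S)$.
\end{pa}

\begin{defn}\label{def:good}
We call $S$ \emph{good} if the following hold.
\begin{enumerate}[label=(G\arabic*)]
\item If $S\leqslant A\leqslant\Aut(S)$ and $|A:S|$ is odd then
$\mu(A)\leqslant|S|_2/\sqrt3$.
\item Either $S=\SL_2(2^f)$ with $f\geqslant3$, or
$b(S)m(S)\leqslant|S|_2$. In the latter case $k(B_0(S))<|S|_2$ unless $S$ is
$\mathsf J_1$, ${}^2\mathsf G_2(q)$, or $\PSL_2(q)$ with
$q\equiv\pm3\pmod8$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:b}
If $S$ is of Lie type in odd characteristic, and $S\not\cong\SL_2(8)$, then
$b(S)=1$, except that $b(\mathrm P\Omega_8^+(q))\leqslant3$.
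\end{lem}

\begin{proof}
By \cite[2.5.12]{GLS98} the diagonal and field automorphisms of odd order
generate a normal subgroup of $\Out(S)$ of odd order. Its index is a power of
$2$, or three times a power of $2$ for $\mathrm P\Omega_8^+(q)$. So it
suffices to show that each of these generators has a representative
centralising a Sylow $2$-subgroup.

The fixed points of a field automorphism of odd order have odd index, by the
order formulae. For ${}^3\mathsf D_4(q)$, where all of $\Out(S)$ counts as
field automorphisms, they contain $\mathsf G_2(q_0)$ with $q$ an odd power of
$q_0$.

Diagonal automorphisms of odd order occur only in types $\mathsf A^\pm$ and
$\mathsf E_6^\pm$. A Sylow $2$-subgroup of $\GL_n^\pm(q)$ lies in a block
diagonal subgroup whose blocks have $2$-power size \cite{CF64}. The scalars
on one block centralise it and realise all determinants of odd order. The
adjoint group of type $\mathsf E_6^\pm$ has a Levi subgroup $L$ of type
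$\mathsf D_5^\pm$ and odd index. This group maps onto the diagonal outer
automorphisms, and $|L:L'Z(L)|$ is a power of $2$, so $Z(L)$ maps onto them
too.
\end{proof}

\begin{prop}\label{prop:BC}
If all nonabelian simple groups are good then Theorems~\ref{thm:B}
and~\ref{thm:C} hold.
\end{prop}

\begin{proof}
As $\Out(S)$ is solvable it has Hall subgroups, so (G1) and
Lemma~\ref{lem:mu}(a) give $\mu(A)\leqslant|A|_2/\sqrt3$ for all almost
simple $A$. For an arbitrary finite group $A$ let $t(A)$ be the number of its
nonabelian simple normal subgroups. We show by induction on $|A|$ that
\[
\mu(A)\leqslant3^{-t(A)/2}|A|_2,\qquad\text{and}\qquad
\mu(A)\leqslant3^{-1/2}|A|_2\ \text{ if $A$ is not solvable.}
\]
This implies Theorem~\ref{thm:C}. If $A$ is solvable we apply
Lemma~\ref{lem:mu}(a) to a Hall $2'$-subgroup.

Suppose $S\lhd A$ and put $C=C_A(S)$, so that $A/C$ is almost simple. Any
$H\geqslant C$ with $|H:C|$ odd is a proper subgroup with
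$t(H)\geqslant t(A)-1$. The claim follows from Lemma~\ref{lem:mu}(c).

Finally, suppose $A$ is not solvable and $t(A)=0$. Let $R$ be the centraliser
of a nonabelian chief factor. If $R\neq1$ we apply Lemma~\ref{lem:mu}(c) to
$R$ and use induction. Otherwise $A$ has a minimal normal subgroup $S^t$ with
$t\geqslant2$. Let $A_0$ be the kernel and $T$ the image of the action of $A$
on the $t$ factors. By Mar\'oti's theorem \cite{Mar05}, a permutation group
of degree $t\geqslant3$ has at most $3^{(t-1)/2}$ classes. Hence
$k(T)\leqslant3^{(t-1)/2}|T|_2$ for all $t\geqslant2$. As
$t(A_0)\geqslant t$, we conclude by Lemma~\ref{lem:mu}(b).

Now let $G$ be as in Theorem~\ref{thm:B}, put $N=O_2(G)$, and take $H$ from
Theorem~\ref{thm:C}. Then $H=N\rtimes K$, where $K$ has odd order and acts
faithfully on $V=N/\Phi(N)$. The coprime $k(GV)$-theorem, which in this case
is due to Gluck \cite{Glu84}, states that $k(V\rtimes K)\leqslant|V|$. So
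$k(H)\leqslant|N|$ by Lemma~\ref{lem:gal}(b). Thus $k(G)\leqslant|G|_2$, and
the inequality is strict if $G$ is not solvable. If $G$ is solvable then it
has a single $2$-block, and the statement on equality is \cite{Rob04}.
\end{proof}

\begin{pa}
The inequality in the next lemma is a familiar consequence of Brauer's main
theorems, compare \cite[Chapter 4]{Sam14}. We give the proof because we need
the case of equality.
\end{pa}

\begin{lem}\label{lem:central}
Let $Z$ be a central $2$-subgroup of a finite group $H$ and let
$\lambda\in\Irr(Z)$. Then at most $k(B_0(H/Z))$ characters of $B_0(H)$ lie
over $\lambda$. If equality holds then $\lambda([u,h])=1$ whenever $u\in H$
is a $2$-element and $[u,h]\in Z$.
\end{lem}

\begin{proof}
For a class function $f$ and a $2$-element $u$, let $f_u$ be the function
$s\mapsto f(us)$ on the elements of odd order in $C_H(u)$. By Brauer's second
and third main theorems, $f\mapsto(f_u)_u$ identifies
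$\mathbb C\Irr(B_0(H))$ with the space of conjugation equivariant families
satisfying $f_u\in\mathbb C\IBr(B_0(C_H(u)))$. The function $f$ lies over
$\lambda$ exactly when $f_{zu}=\lambda(z)f_u$ for all $u$ and all $z\in Z$.

The span of the characters over $\lambda$ is therefore a direct sum, indexed
by the classes of $2$-elements $uZ$ of $H/Z$. The summand for $u$ is an
eigenspace of the group $\{h\mid[u,h]\in Z\}$ on the permutation module
$\mathbb C\IBr(B_0(C_H(u)))$, namely that for the linear character
$h\mapsto\lambda([u,h])$. Each orbit contributes at most $1$ to its
dimension, and exactly $1$ when $\lambda=1$. The trivial Brauer character
contributes only if the linear character is trivial. Finally, the characters
of $B_0(H)$ over $1_Z$ are those of $B_0(H/Z)$, see \cite[9.10]{Nav98}.
\end{proof}

\begin{prop}\label{prop:A}
If all nonabelian simple groups are good then Theorem~\ref{thm:A} holds.
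\end{prop}

\begin{proof}
We use induction on $|G|$ and may assume $O_{2'}(G)=1$. Let $E$ be the layer
of $G$. If $E=1$ then Theorem~\ref{thm:B} applies, so assume $E\neq1$. The
centre $Z=Z(E)$ is a $2$-group.

\emph{The case $Z\neq1$.} Let $C=C_G(Z)$ and $Q\in\Syl_2(C)$. By transfer,
$Z\leqslant Q\cap Z(C)\cap C'\leqslant Q'$, so $P$ is nonabelian. Let
$\lambda\in\Irr(Z)$, $H=G_\lambda$ and $Y=\ker\lambda$. By the third main
theorem, the Clifford correspondent $\psi\in\Irr(H)$ of a character of
$B_0(G)$ over $\lambda$ belongs to $B_0(H)$. As $Y$ is central in $C$, the
block of $H/Y$ containing $\psi$ covers $B_0(C/Y)$.

An element of $H$ centralising $Q/Y$ fixes all commutators in $Q$, so it lies
in $C$. Thus $B_0(H/Y)$ is the only block covering $B_0(C/Y)$, see
\cite[9.19, 9.20]{Nav98}. Applying Lemma~\ref{lem:central} to $H/Y$ and using
induction we get
\[
k(B_0(G))\leqslant\sum_{\lambda\in\Irr(Z)/G}k(B_0(G_\lambda/Z))
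\leqslant|Z||G:Z|_2=|P|.
\]
Equality would force $Z$ to be central and $P/Z$ to be abelian. The last part
of Lemma~\ref{lem:central} would then make $P$ abelian. So the inequality is
strict.

\emph{The case $Z=1$.} Write $E=S_1\times\dots\times S_t$ with $S_i$ simple.
Put $I=\prod_iI(S_i)\lhd\Aut(E)$ and let $K\lhd G$ consist of the elements
inducing an element of $I$ on $E$. The index $|I:E|$ is odd, and $I$ is the
product of $E$ and the centraliser of a Sylow $2$-subgroup. In this situation
the Alperin--Dade theorem \cite{Alp76,Dad77} says that multiplication by the
principal block idempotent $e_I$ is an isomorphism $B_0(E)\to B_0(I)$ of block
algebras. Here we work over a sufficiently large $2$-adic ring $\mathcal O$.
Hence the algebra homomorphism
\[
\mathcal OKe_E\to B_0(I)\otimes\mathcal O[K/E],\qquad
ge_E\mapsto\bar ge_I\otimes gE,
\]
where $\bar g$ is the image of $g$ in $I$, is bijective on each component of
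the $K/E$-grading. It follows that $B_0(K)\cong B_0(E)\otimes B_0(K/E)$. So
each $\theta\in\Omega:=\Irr(B_0(E))$ is $K$-stable and lies under exactly
$k(B_0(K/E))$ characters of $B_0(K)$. Put $X=G/K$. The Clifford
correspondence and Lemma~\ref{lem:gal}(b) give
\begin{equation}\label{eq:one}
k(B_0(G))\leqslant k(B_0(K/E))\cdot\Sigma,\qquad
\Sigma=\sum_{\theta\in\Omega/X}k(X_\theta)
=\frac1{|X|}\sum_{\substack{x,y\in X\\xy=yx}}|\Omega^{\langle x,y\rangle}|.
\end{equation}

We now compare $\Omega$ with a module. If $S_i=\SL_2(q)$ with
$q=2^f\geqslant8$, let $V_i=\mathbb F_q$ with the Galois action of
$\Out(S_i)$. Here $B_0(S_i)$ contains all characters except the Steinberg
character. A field automorphism with fixed field $\mathbb F_{q_0}$ fixes
$q_0+1$ classes, so it fixes $q_0$ characters of $B_0(S_i)$. In particular
$I(S_i)=S_i$. For every other $S_i$ let $V_i$ be an $\mathbb F_2$-space of
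order $m(S_i)$ with trivial action of $\Aut(S_i)$.

The group $\Aut(E)/I$ is a product of wreath products, so it acts on
$V=\bigoplus_iV_i$. Considering the orbits of a subgroup $Y\leqslant X$ on
$\{1,\dots,t\}$ one at a time shows that $|\Omega^Y|\leqslant|V^Y|$. Let
$X_0=C_X(V)$ and $X_1=X/X_0$. Each commuting pair in $X_1$ has $|X_0|^2$
preimages. By Theorem~\ref{thm:B} we obtain
\begin{equation}\label{eq:two}
\Sigma\leqslant|X_0|\sum_{v\in V/X_1}k((X_1)_v)
=|X_0|\,k(\Irr(V)\rtimes X_1)\leqslant|X_0||V||X_1|_2.
\end{equation}
The group $X_0$ embeds in $\prod\Aut(S_i)/I(S_i)$, taken over the factors of
the second sort. So $|X_0|_{2'}|V|\leqslant|E|_2$ by (G2). Together with
\eqref{eq:one} and induction this gives
\[
k(B_0(G))\leqslant|K:E|_2|X|_2|E|_2=|P|.
\]

Assume equality holds throughout. Then $|\Omega|=|V|=|E|_2$, the group $X_0$
acts trivially on $\Omega$, and both $K/E$ and $\Irr(V)\rtimes X_1$ have
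abelian Sylow $2$-subgroups. In particular $|X_1|$ is odd. Each $S_i$ is one
of the groups named in (G2), all of which have abelian Sylow $2$-subgroups.
For the factors of the second sort $\Aut(S_i)/I(S_i)$ is trivial, except for
$\PSL_2(q)$. There it has order $2$ and exchanges two characters of
$B_0(S_i)$ of degree $(q\pm1)/2$. Thus $X_0=1$. Now $E\times C_G(E)$ has odd
index in $G$, so $P$ is abelian.
\end{proof}

\section{Alternating Groups, Sporadic Groups and Characteristic $2$}
\label{sec:easy}

\begin{assumption}
In this section $S$ is alternating, sporadic, or of Lie type in
characteristic $2$, including the Tits group. We exclude the groups
isomorphic to some $\PSL_2(q)$ and the group
$\mathsf G_2(2)'\cong\mathrm{PSU}_3(3)$, which are treated later.
\end{assumption}

\begin{prop}\label{prop:easy}
The group $S$ is good.
\end{prop}

\begin{proof}
We have $\mu(A)\leqslant|A:S|k(S)$ and $m(S)<2k(S)$, so $S$ is good if
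\begin{equation}\label{eq:easy}
2\,|\Out(S)|_{2'}\,k(S)\leqslant|S|_2.
\end{equation}
By \cite{Atlas} this holds for the sporadic groups other than
$\mathsf M_{11}$ and $\mathsf J_1$, for the Tits group, and for $\Alt_n$ with
$8\leqslant n\leqslant11$. For $12\leqslant n\leqslant29$ it follows because
$k(\Alt_n)$ is at most twice the number of partitions of $n$. For
$n\geqslant30$ it follows from $k(\Alt_n)\leqslant3^{(n-1)/2}$ and
$|\Alt_n|_2\geqslant2^{n-1}/(n+1)$.

Let $S$ be of Lie type over $\mathbb F_q$, with $q=2^f$, and not a Suzuki or
Ree group. Suppose the algebraic group has rank $r$ and $N$ positive roots.
Then $|S|_2=q^N$ and $k(S)\leqslant27.2q^r$ by \cite[Theorem 1.1]{FG12}. This
gives \eqref{eq:easy} except in types $\mathsf A_2^\pm$ and $\mathsf B_2$ and
for the groups $\mathsf A_3^\pm(2)$. For the remaining families we use the
known class numbers
\begin{gather*}
k(\mathsf A_2^\pm(q))\leqslant q^2+q+10,\qquad k(\mathsf B_2(q))=q^2+2q+3,\\
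k({}^2\mathsf B_2(q))=q+3,\qquad k({}^2\mathsf F_4(q))=q^2+4q+17.
\end{gather*}
Apart from $\mathsf A_3(2)\cong\Alt_8$, this leaves the following groups, see
\cite{Atlas}.
\[
\begin{array}{c|cccccc}
S&\mathsf A_2(4)&\mathsf A_2^-(4)&\mathsf A_2(8)&\mathsf A_2^-(8)
 &\mathsf A_3^-(2)&{}^2\mathsf B_2(8)\\\hline
k(S)&10&22&72&28&20&11\\
|\Out(S)|_{2'}&3&1&3&9&1&3\\
|S|_2&64&64&512&512&64&64
\end{array}
\]
All but the last satisfy \eqref{eq:easy}. For ${}^2\mathsf B_2(8)$ we have
$\mu(A)\leqslant33<64/\sqrt3$ and $b(S)m(S)\leqslant48$.

Finally, $\Out(S)$ is a $2$-group for $S=\Alt_7$, $\mathsf J_1$,
$\mathsf M_{11}$, and $|S|_2=8,8,16$ respectively. The sums in
Lemma~\ref{lem:tools}(a) are less than $4.5$, $4$ and $6.1$, which gives
(G1). The principal blocks have $5$, $8$ and $8$ characters, which gives
(G2).
\end{proof}

\section{The Groups $\PSL_2(q)$, ${}^2\mathsf G_2(q)$, ${}^3\mathsf D_4(q)$}
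\label{sec:small}

\begin{pa}\label{pa:cyc}
For these groups an extension $A$ as in (G1) has the form
$S\rtimes\langle\varphi\rangle$, where $\varphi$ is a field automorphism of
odd order $e$. If each non-trivial power of $\varphi$ fixes at most $c$
classes of a $\varphi$-stable subgroup $H\leqslant S$, then
$k(H\langle\varphi\rangle)\leqslant k(H)+(e-1)c$ by Lemma~\ref{lem:gal}(c).
\end{pa}

\begin{prop}\label{prop:L2}
The simple groups $S=\PSL_2(q)$ are good.
\end{prop}

\begin{proof}
We regard $\PSL_2(4)$ as $\PSL_2(5)$. For odd $q$ the Sylow $2$-subgroups are
dihedral and $k(B_0(S))=|S|_2/4+3$, see \cite{Bra74}. So (G2) follows from
Lemma~\ref{lem:b}. For $q=9$ Lemma~\ref{lem:tools}(a) gives
$\mu(S)<4.1<8/\sqrt3$, so assume $q\neq9$.

Let $q$ be a power of the prime $p$, let $U\in\Syl_p(S)$ and put
$d=\gcd(2,q-1)$. We have $k(S)=(q+5)/2$ for odd $q$ and $k(S)=q+1$ for even
$q$. A non-trivial power of $\varphi$ has fixed field $\mathbb F_{q_0}$ with
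$q_0\leqslant q^{1/3}$, and it fixes $k(\PSL_2(q_0))$ classes. So
\ref{pa:cyc} gives $k(A)\leqslant q$ for odd $q$ and $k(A)\leqslant2(q+1)$
for even $q$.

We claim that $k(X)/|A:X|\leqslant2/d$ whenever $S\not\leqslant X\leqslant A$.
Put $X_0=X\cap S$. If $O_p(X_0)\neq1$ then $X$ lies in a conjugate of
$N_A(U)$, and by Lemma~\ref{lem:gal}(a) we may assume $X=N_A(U)$. This group
has index $q+1$, and $de$ of its characters are non-trivial on $U$. Hence
\[
k(X)\leqslant de+\bigl(q-1+(e-1)(q^{1/3}-1)\bigr)/d\leqslant2(q+1)/d.
\]
If $O_p(X_0)=1$ then Dickson's classification leaves three possibilities.
Either $X_0$ is cyclic or dihedral, of index at least $q(q-1)/2$ and with
$k(X_0)\leqslant q+1$; or it is $\Alt_4$, $\mathfrak S_4$ or $\Alt_5$; or it
is a subfield group $\PSL_2(q_1)$ or $\mathrm{PGL}_2(q_1)$, with
$k(X_0)\leqslant q_1+2$. In each case
$k(X)\leqslant ek(X_0)\leqslant|S:X_0|\leqslant|A:X|$. This proves the claim.

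Now let $G/N=A$ and $M=M(G,N)$. By Lemma~\ref{lem:gal}(b),
\[
k(G)\leqslant(2/d)\,k(N)+k(A)\,|\Irr(N)^S|.
\]
If $q$ is odd then the Schur multiplier of $S$ has order $2$. So each member
of $\Irr(N)^S$ has $q$ extensions to the preimage of $U$. Thus
$|\Irr(N)^S|\leqslant M/q$ and $\mu(A)\leqslant2<4/\sqrt3$. If $q$ is even
then $|\Irr(N)^S|\leqslant M/(q+1)$ by Lemma~\ref{lem:tools}(a), so
$\mu(A)\leqslant4<8/\sqrt3$.
\end{proof}

\begin{prop}\label{prop:ree}
The groups ${}^2\mathsf G_2(q)$ with $q\geqslant27$ are good, and the groups
${}^3\mathsf D_4(q)$ with $q$ odd satisfy \textup{(G1)}.
\end{prop}

\begin{proof}
By Lawther--Liebeck--Seitz \cite[Theorem 1]{LLS02}, the hypothesis of
Lemma~\ref{lem:tools}(c) holds with $f=1/(q^2-q+1)$ for ${}^2\mathsf G_2(q)$
and with $f=1/(q^4-q^2+1)$ for ${}^3\mathsf D_4(q)$.

Let $S={}^2\mathsf G_2(q)$. Then $k(S)=q+8$ and $k(B_0(S))=|S|_2=8$, and $S$
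has an element of order $q+\sqrt{3q}+1$, see \cite{War66}. So (G2) holds by
Lemma~\ref{lem:b}. By Shintani descent a non-trivial field automorphism fixes
at most $q^{1/3}+8$ classes, so $k(A)\leqslant3q$ by \ref{pa:cyc}. Hence
$\mu(A)<4.2<8/\sqrt3$.

Let $S={}^3\mathsf D_4(q)$. Its Lusztig series have at most $8$ members. They
are indexed by the semisimple classes of the dual group, which the
fundamental characters identify with $\mathbb F_q\times\mathbb F_{q^3}$. A
non-trivial power of $\varphi$ fixes at most $q^2$ of these classes. As
$e\leqslant q$ we get $k(A)\leqslant8(q^4+q^3)$. There is a cyclic torus of
order $q^4-q^2+1$, so
\[
\mu(A)\leqslant1+\frac{16(q^4+q^3)}{q^4-q^2+1}<25<\frac{64}{\sqrt3}
\leqslant\frac{|S|_2}{\sqrt3}.\qedhere
\]
\end{proof}

\section{Maximal Tori of Reductive Groups}\label{sec:gen}

\begin{assumption}
For the rest of the paper $\bG$ is a simple algebraic group of adjoint type
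in odd characteristic $p$, with a Frobenius endomorphism $F$ defining an
$\mathbb F_q$-structure, and $S=O^{p'}(\bG^F)$ is simple.
\end{assumption}

\begin{pa}
Fix a maximally split $F$-stable maximal torus $\bT$, with Weyl group $W$.
Write $F=\gamma F_q$, where $\gamma$ is a graph automorphism and $F_q$ is a
standard Frobenius map. The $\bG^F$-classes of maximal tori $T_w$ of $\bG^F$
are indexed by the $W$-classes of elements $w$ of the coset $W\gamma$.

Let $\delta(w)$ be the number of odd divisors of the order of $w$. Let $n_w$
be the number of $C_W(w)$-orbits on the $2$-elements of $T_w\cap S$. As
$\bG^F=T_wS$, we have
\[
\frac1{|S|_2}\sum_w\delta(w)n_w\leqslant
\Theta:=\frac1{|\bG^F|_2}\sum_w\delta(w)|T_w|_2,
\]
where $w$ runs over class representatives. The point of the next result is
that the bound does not depend on the order of the field automorphisms. The
proof is a variation on the usual construction of Shintani descent.
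\end{pa}

\begin{prop}\label{prop:cover}
Assume $\gamma^2=1$ and let $A$ be as in \textup{(G1)}. Then
$\mu(A)\leqslant\sum_w\delta(w)n_w$, where the bound is to be multiplied by
$3$ if $S=\mathrm P\Omega_8^+(q)$.
\end{prop}

\begin{proof}
Let $e$ be the odd part of $\log_pq$, write $q=q_0^e$ and put
$F_0=\gamma F_{q_0}$, so that $F=F_0^e$. Form the abstract group
$\Gamma=\bG\rtimes\langle F_0\rangle$ and set
$\widetilde A=C_\Gamma(F)/\langle F\rangle$. This is a normal subgroup of
$\Aut(S)$. Its index is a power of $2$, apart from a factor $3$ for
$\mathrm P\Omega_8^+(q)$. By Lemma~\ref{lem:mu}(a) we may assume
$A\leqslant\widetilde A$. We will construct cosets as in
Lemma~\ref{lem:tools}(b).

\emph{The cosets.} Let $\widehat W$ be the Tits group. It is an extension of
$W$ by a $2$-group, normalised by $\gamma$ and centralised by $F_{q_0}$. Lift
each representative $w$ to $\widehat W\langle\gamma\rangle$ and write the lift
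as $c\cdot n\gamma$, where $c$ is its odd part and $n\gamma$ its $2$-part.
Then $F_w=nF_0$ commutes with $c$.

Choose a $w$-fixed cocharacter $\lambda$ of $\bT$ which is orthogonal only to
those roots that are orthogonal to all $w$-fixed cocharacters. Let $\bU_w$ be
generated by the root subgroups for the roots $\alpha$ with
$\langle\alpha,\lambda\rangle>0$. It is normalised by $\bT$, $c$ and $F_w$.

Let $i$ be odd, let $j$ be prime to $o(c)$, and put $\sigma=c^jF_w^i$. The
image of $\sigma$ in $W\gamma$ generates $\langle w\rangle$. It is therefore
$W$-conjugate to $w$, as $W\langle\gamma\rangle$ is a rational group. On the
$2^r$-torsion of $\bT$ the element $c$ acts with odd order and $F_w$ acts with
$2$-power order. Hence the Sylow $2$-subgroup $Q_w$ of $\bT^\sigma$ is
centralised by both, and does not depend on $i$ and $j$. Taking $i=e$
identifies $Q_w$ with the Sylow $2$-subgroup of $T_w$.

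For each of the $\delta(w)$ divisors $m$ of $o(c)$, put $F'=c^mF_w^e$. By the
Lang--Steinberg theorem $F'$ is $\bG$-conjugate to $F$. We fix such a
conjugation and use it to identify $C_\Gamma(F')/\langle F'\rangle$ with
$\widetilde A$. By coprime action, $Q_w\cap S$ is the image of the analogue of
$Q_w$ in the simply connected cover of $\bG$, so it does not depend on $m$.
For $u$ in a set of representatives of the $n_w$ orbits of $C_W(w)$ on
$Q_w\cap S$, let $H\leqslant\widetilde A$ be the image of
\[
\bigl(\bT\,C_{\bU_w}(u)\bigr)^{F'}\langle c,F_w\rangle.
\]
This group is solvable, has $u$ in its centre, and satisfies
$\widetilde A=SH$. Let $K$ be a Hall $2'$-subgroup of $H\cap A$. We claim
that every class of $A$ meets one of the $\sum_w\delta(w)n_w$ cosets $uK$.

\emph{Proof of the claim.} Let $x\in A$. We may replace $x$ by another
generator of $\langle x\rangle$ with the same $2$-part. So we may assume that
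$x$ is the image of some $\tilde x\in\bG^FF_0^i$, where $e=id$. Then
$F=y\tilde x^d$ for an element $y\in\bG$ commuting with $\tilde x$. Note that
$\tilde x$ acts on $\bG$ as a Frobenius endomorphism. Let $y=sv$ be the
Jordan decomposition and put $\bC=C_\bG^\circ(s)$. Then $v\in\bC$. Choose an
$\tilde x$-stable maximal torus in an $\tilde x$-stable Borel subgroup of
$\bC$.

We now conjugate the triple $(\tilde x,y,F)$ by elements of $\bG$, in three
steps. First, by the Lang--Steinberg theorem, we arrange that the chosen
torus is $\bT$ and that $\tilde x=\sigma=c^jF_w^i$ for some $w$. Here $j$ may
be any integer prime to $o(c)$, and we choose it so that $c^{jd}=c^m$ with
$m=\gcd(d,o(c))$. Thus $\sigma^d=F'$. Let $u\in Q_w$ be the element for which
$u^{-d}$ is the $2$-part of $s$. The group $N_\bG(\bT)^\sigma$ induces
$C_W(w)$ on $Q_w$, so we can move $u$ to any member of its orbit.

Secondly, $\bT$ lies in a $\sigma$-stable Borel subgroup of $\bC$. The sum of
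the corresponding positive coroots is $w$-fixed and is orthogonal to no root
of $\bC$. Hence $\lambda$ is orthogonal to no root of $\bC$. So
$\bU_w\cap\bC$ is the unipotent radical of a $\sigma$-stable Borel subgroup
of $\bC$. Conjugating in $\bC^\sigma$, we arrange that $v\in\bU_w$.

Thirdly, $y$ now lies in the connected $\sigma$-stable group
$\bT\,C_{\bU_w}(u)$, and $F$ has become $yF'$. By the Lang--Steinberg theorem
an element of this group conjugates $yF'$ to $F'$. This fixes $u$ and moves
$\sigma$ into $(\bT\,C_{\bU_w}(u))^{F'}\sigma$.

Modulo $\langle F'\rangle$ we have $\tilde x^d=y^{-1}$. So we have found a
$\bG^F$-conjugate of $x$ which lies in $H$ and has $2$-part $u$. Here $u\in S$
because $|A:S|$ is odd. As $\widetilde A=SH$ and $u\in Z(H)$, some
$S$-conjugate of $x$ has the same two properties, and it lies in $A$. By
Hall's theorem it is conjugate in $H\cap A$ to an element of $uK$.
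\end{proof}

\begin{pa}\label{pa:eps}
We now turn to (G2). Let $H=\bH^F$, with $\bH$ connected reductive. Let
$\varepsilon(H)$ be the number of characters in the Lusztig series
$\mathcal E(H,[t])$, as $t$ runs over the $2$-elements of the dual group
$H^\star$. By Brou\'e--Michel \cite{BM89} these series contain
$\Irr(B_0(H))$. By the Jordan decomposition \cite{Lus88}, the size of
$\mathcal E(H,[t])$ is the number of unipotent characters of
$C_{H^\star}(t)$. For a disconnected centraliser this means the characters
lying over unipotent characters of the connected part.

Let $\tau(H)=\sum|T|_2$, summed over the classes of maximal tori of $H$, or
equivalently of $H^\star$. Assume $Z(\bH)$ is connected, so that the
centralisers of semisimple elements in the dual group are connected. Counting
the classes of pairs $(T,t)$ with $t\in T$ a $2$-element gives
\begin{equation}\label{eq:tau}
\sum_{[t]}\#\{\text{classes of maximal tori of }C_{H^\star}(t)\}
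\leqslant\tau(H).
\end{equation}
If all components of a connected reductive group are of type $\mathsf A$ then
it has as many unipotent characters as classes of maximal tori.
\end{pa}

\begin{pa}\label{pa:a}
Define $a\geqslant2$ by $(q^2-1)_2=2^{a+1}$, and fix $q$ modulo $4$. The
$2$-parts of the orders of $\bG^F$ and its tori are then monomials in $2^a$.
Each ratio estimated below is a polynomial in $2^a$ with non-negative
coefficients, divided by a monomial of at least the same degree. It is
therefore largest when $a=2$. \emph{All numerical values below are given for
$a=2$.}

We will use three rapidly convergent products. Put $w_j=2j$ for odd $j$ and
$w_j=4j$ for even $j$. Then
\begin{gather*}
c_1=\prod_{j\geqslant2}(1-j4^{1-j})^{-1}<2.71,\qquad
c_2=\prod_{j\geqslant1}(1-2j_{2'}4^{-j})^{-1}<2.58,\\
c_3=\prod_{j\geqslant1,\ j\neq2}(1-w_j8^{-j/2})^{-1}<7.1.
\end{gather*}
Note that $c_1c_2<7$ and $1/\sqrt3>0.577$. In the expansion of a product
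$\prod_j(1-x_j)^{-1}$ with $0\leqslant x_j<1$, the terms of odd degree
contribute at most one half of the total. Finally, we write
$\mathsf P(x)=\prod_{j\geqslant1}(1-x^j)^{-1}$.
\end{pa}

\section{Type $\mathsf A_{n-1}$}\label{sec:A}

\begin{assumption}
In this section $S=\PSL_n(z)$ with $n\geqslant3$ and $z=\pm q$, where a
negative parameter denotes the unitary group. We put $H_n=\GL_n(z)$.
\end{assumption}

\begin{lem}\label{lem:A1}
The group $S$ satisfies \textup{(G1)}.
\end{lem}

\begin{proof}
We may compute $\Theta$ in $H_n$. The torus for a partition $\lambda$ of $n$
has order $\prod_i|z^{\lambda_i}-1|$, and
$\delta(w)\leqslant\prod_i(\lambda_i)_{2'}$. First let $n\geqslant4$.

If $z\equiv1\pmod4$ then $|H_n|_2=4^n(n!)_2$ and
$\delta(w)|T_w|_2\leqslant\prod_i4\lambda_i$. A partition of $n$ is
determined by its parts greater than $1$, so
\begin{equation}\label{eq:A1}
\Theta\leqslant c_1/(n!)_2<0.34.
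\end{equation}
If $z\equiv3\pmod4$ then $|H_n|_2=2^{n-m}8^m(m!)_2$ with
$m=\lfloor n/2\rfloor$, and
$\delta(w)|T_w|_2\leqslant\prod_iw_{\lambda_i}$. The sum of these products is
$140$ for $n=4$ and $338$ for $n=5$. In general it is at most $8^{n/2}c_3$.
For odd $n$ it is at most half of this, since the number of odd parts is odd.
Thus
\begin{equation}\label{eq:A3}
\Theta\leqslant140/512\ \ (n=4),\qquad
\Theta\leqslant338/1024\ \ (n=5),\qquad
\Theta<7.1/16\ \ (n\geqslant6).
\end{equation}

For $n=3$ we count orbits. The identity, a transposition and a $3$-cycle have
$\delta(w)=1,1,2$. If $z\equiv1\pmod4$ then the numbers $n_w$ are
$(4^a+3\cdot2^a+2)/6$, $3\cdot2^{a-1}$ and $1$, while $|S|_2=2^{2a+1}$. If
$z\equiv3\pmod4$ they are $2$, $2^a+1$ and $1$, while $|S|_2=2^{a+2}$. So
$\sum_w\delta(w)n_w/|S|_2$ is at most $13/32$ or $9/16$, respectively. In all
cases Proposition~\ref{prop:cover} gives (G1).
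\end{proof}

\begin{prop}\label{prop:typeA}
The group $S$ is good.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:b} and~\ref{lem:A1} it suffices to show that
$k(B_0(S))<|S|_2$. Put $g_n=\varepsilon(H_n)$, so that
$g_n\leqslant\tau(H_n)$ by \eqref{eq:tau}. The ratio $\tau(H_n)/|H_n|_2$ is
$1$ for $n=1$, at most $3/4$ for $n=2$, at most $13/16$ for $n=3$, and at
most $\Theta$ for $n\geqslant4$.

The characters counted by $g_n$ correspond to the partition-valued functions
of total size $n$ on the $2$-power roots of unity which are invariant under
$\zeta\mapsto\zeta^z$. The Sylow $2$-subgroup $L$ of the cyclic group
$\Irr(H_n/\SL_n(z))$ acts on them by translation. Put $d=\gcd(n,z-1)_2$. The
subgroup of $L$ of order $2^j$ has $g_{n/2^j}$ fixed points if $2^j$ divides
$d$, and none otherwise. None of these characters $\chi$ is fixed by a
non-trivial linear character of odd order, so $\chi$ has $|L_\chi|$
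constituents on $\SL_n(z)$. Hence
$k(B_0(S))\leqslant|L|^{-1}\sum_\chi|L_\chi|^2$. As
$|S|_2=|H_n|_2/(d|L|)$, we obtain
\begin{equation}\label{eq:SL}
\frac{k(B_0(S))}{|S|_2}\leqslant\frac d{|H_n|_2}
\Bigl(g_n+\sum_{1<2^j\mid d}3\cdot4^{j-1}g_{n/2^j}\Bigr).
\end{equation}
If $d=1$ we are done. Otherwise $n$ is even, and the right hand side is at
most $d\bigl(\Theta+(d^2-1)|H_{n/2}|_2/|H_n|_2\bigr)$.

If $z\equiv3\pmod4$ then $d=2$. By \eqref{eq:A3} the bound is at most
$2(140/512+3/32)<1$ for $n=4$, and at most $2(7.1/16+3/64)<1$ for
$n\geqslant6$.

If $z\equiv1\pmod4$ then by \eqref{eq:A1} the bound is at most
$d(2.71/(n!)_2+d^28^{-n/2})$. As $d\leqslant n_2$, this is less than $1$ for
$n\geqslant6$. For $n=4$ we use
\[
\sum_ng_nx^n=\mathsf P(x)^{2^a}\prod_{j\geqslant1}
\mathsf P(x^{2^j})^{2^{a-1}},
\]
which gives $g_1=4$, $g_2=16$ and $g_4=140$. The right hand side of
\eqref{eq:SL} is then $4(140+48+48)/2048<1$.
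\end{proof}

\section{Types $\mathsf B_n$, $\mathsf C_n$ and $\mathsf D_n$}\label{sec:BCD}

\begin{assumption}
In this section $S$ is $\Omega_{2n+1}(q)$ with $n\geqslant2$,
$\mathrm{PSp}_{2n}(q)$ with $n\geqslant3$, or
$\mathrm P\Omega_{2n}^\eta(q)$ with $n\geqslant4$ and $\eta=\pm1$.
\end{assumption}

\begin{pa}
We say that a quadratic space of dimension $2n$ and sign $\eta$, or one of its
groups, is of the \emph{first kind} if $q^n\equiv\eta\pmod4$. Otherwise it is
of the \emph{second kind}. A space is of the first kind exactly when its
determinant is a square, so the kind is multiplicative on orthogonal sums.
\end{pa}

\begin{lem}\label{lem:BCD1}
The group $S$ satisfies \textup{(G1)}.
\end{lem}

\begin{proof}
The tori are indexed by pairs of partitions $(\lambda,\nu)$ of total size $n$
and have order $\prod_i(q^{\lambda_i}-1)\prod_i(q^{\nu_i}+1)$. In type
$\mathsf D_n$ the number of parts of $\nu$ is even if $\eta=1$ and odd if
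$\eta=-1$, and some pairs with $\nu$ empty label two classes. Substituting
$-q$ for $q$ permutes these orders up to sign, and preserves both $\delta(w)$
and the kind. So we may calculate as if $q\equiv1\pmod4$. Then
\[
\delta(w)|T_w|_2\leqslant\prod_i4\lambda_i\prod_i2(\nu_i)_{2'},
\]
and the sum of the right hand side over all pairs is at most $4^nc_1c_2$.

In types $\mathsf B_n$ and $\mathsf C_n$ we have $|\bG^F|_2=8^n(n!)_2$. So
$\Theta<7/16$ for $n\geqslant3$, while $\Theta=(16+8+8+4+2)/128$ for $n=2$.

For type $\mathsf D_n$ of the first kind we have $|\bG^F|_2=8^n(n!)_2/2$, and
the sum over the tori is at most $4^n(c_1c_2+c_1)$. So $\Theta<10/64$, which
leaves room for the factor $3$ in Proposition~\ref{prop:cover}.

For the second kind we have $|\bG^F|_2=2\cdot8^{n-1}((n-1)!)_2$. Here $\nu$
has an odd number of parts, so the sum is at most $4^nc_1c_2/2$ and
$\Theta<7/16$. Now apply Proposition~\ref{prop:cover}.
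\end{proof}

\begin{prop}\label{prop:BCD}
The group $S$ is good.
\end{prop}

\begin{proof}
We compute $\varepsilon$ by generating functions, as is done for odd primes
in \cite{Mal18}. Put
\begin{gather*}
\theta=\sum_{k\geqslant0}x^{k^2+k},\qquad
\theta_0=\sum_{k\in2\mathbb Z}x^{k^2},\qquad
\theta_1=\sum_{k\in1+2\mathbb Z}x^{k^2},\\
h=\mathsf P(x)^{2^{a-1}+3}\prod_{j\geqslant1}\mathsf P(x^{2^j})^{2^{a-2}}.
\end{gather*}
By Lusztig's theory of symbols \cite{Lus77}, the unipotent characters of
$\Sp_{2n}(q)$ or $\SO_{2n+1}(q)$ are counted by the coefficient of $x^n$ in
$\mathsf P(x)^2\theta$. For the full orthogonal groups of dimension $2n$ the
series are $\mathsf P(x)^2\theta_0$ for the first kind and
$\mathsf P(x)^2\theta_1$ for the second. These two series have the same
coefficients in odd degree, which is why we may use the kind in place of the
sign. The unipotent characters fixed by multiplication with the determinant
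occur only for the first kind, and are counted by $\mathsf P(x^2)$.

The centraliser of a $2$-element $t$ in a full isometry group is the product
of the isometry groups of the eigenspaces for $\pm1$ and of general linear or
unitary groups. There is one of the latter for each orbit of
$\langle q,-1\rangle$ on the remaining $2$-power roots of unity. There are
$2^{a-1}-1$ such orbits of size $2$, and $2^{a-2}$ of size $2^{j+1}$ for each
$j\geqslant1$. So these factors together contribute $h/\mathsf P(x)^4$. In the
orthogonal case the subspaces on which they act are of the first kind.

It follows that $\varepsilon(\SO_{2n+1}(q))$ is counted by $h\theta^2$ and
$\varepsilon(\Sp_{2n}(q))$ by $h\theta(\theta_0+\theta_1)$.

For $\SO_{2n}^\eta(q)$ consider the pairs $(t,\psi)$, up to conjugacy in the
full orthogonal group, where $t\in\SO_{2n}^\eta(q)$ is a $2$-element and
$\psi$ is a unipotent character of its full centraliser. Their number $X$ is
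counted by $h(\theta_0^2+\theta_1^2)$ for the first kind and by
$2h\theta_0\theta_1$ for the second. Let $X'$ be the number of pairs with
$\psi\det=\psi$. It is zero for the second kind. For the first it is counted
by $h\mathsf P(x^2)^2/\mathsf P(x)^4$, whose coefficients are at most those
of $h$. Clifford theory for a subgroup of index $2$ gives
$2\varepsilon(\SO_{2n}^\eta(q))=X+3X'$.

We have $k(B_0(S))\leqslant\varepsilon(\Sp_{2n}(q))$ in the symplectic case
and $k(B_0(S))\leqslant2\varepsilon(\SO)$ in the orthogonal cases. So
$k(B_0(S))$ is at most the coefficient of $x^n$ in the series listed below.
This coefficient is a polynomial in $2^a$ with non-negative coefficients. Its
degree is at most $n$, and at most $n-1$ in the last row, so \ref{pa:a}
applies. For $a=2$ we have $h=1+5x+21x^2+70x^3+213x^4+\cdots$ and
$h(1/4)<6.95$.
\[
\begin{array}{l|l|c|l|l}
S&\text{series}&\text{at }1/4&|S|_2&\text{coefficients}\\\hline
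\Omega_{2n+1}(q)&2h\theta^2&<16&2^{3n-1}(n!)_2&46\ (n=2),\ 160\ (n=3)\\
\mathrm{PSp}_{2n}(q)&h\theta(\theta_0+\theta_1)&<12&2^{3n-1}(n!)_2
 &119\ (n=3)\\
\text{first kind}&h(\theta_0^2+\theta_1^2+3)&<30&8^{n-1}(n!)_2&940\ (n=4)\\
\text{second kind}&2h\theta_0\theta_1&<8&8^{n-1}((n-1)!)_2&280\ (n=4)
\end{array}
\]
The listed coefficients are less than $|S|_2$. For $\mathrm P\Omega_8^+(q)$ we
even have $k(B_0(S))\leqslant|S|_2/4$, since $940<4096/4$. For all other $n$
the coefficient is at most $4^n$ times the value of the series at $1/4$. On
the other hand $|S|_2/4^n$ is then at least $64$ in the first two rows and at
least $32$ in the last two. So (G2) follows from Lemma~\ref{lem:b}, and (G1)
is Lemma~\ref{lem:BCD1}.
\end{proof}

\section{Exceptional Types}\label{sec:exc}

\begin{assumption}
In this section $S$ is one of $\mathsf G_2(q)$, ${}^3\mathsf D_4(q)$,
$\mathsf F_4(q)$, $\mathsf E_6^\pm(q)$, $\mathsf E_7(q)$, $\mathsf E_8(q)$.
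\end{assumption}

\begin{prop}\label{prop:exc}
The group $S$ is good.
\end{prop}

\begin{proof}
For $\mathsf G_2(q)$ and ${}^3\mathsf D_4(q)$ we have $|S|_2=64$. There are
four classes of tori with $|T_w|_2=16,8,8,4$, and two, respectively three,
classes of tori of odd order. The centralisers of non-trivial $2$-elements in
the dual group have only components of type $\mathsf A$. The group $S$ itself
has $10$, respectively $8$, unipotent characters. So \eqref{eq:tau} gives
$k(B_0(S))\leqslant38+4$, respectively $39+1$, and (G2) follows from
Lemma~\ref{lem:b}.

For $\mathsf G_2(q)$ we have $-1\in W$, so $n_w\leqslant(|T_w|_2+4)/2$. The
two tori of odd order have $\delta(w)=2$ and $n_w=1$, and the others have
$\delta(w)=1$. Thus $\sum_w\delta(w)n_w\leqslant30<64/\sqrt3$, which gives
(G1). For ${}^3\mathsf D_4(q)$ condition (G1) is part of
Proposition~\ref{prop:ree}.

In the remaining types we have
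\begin{equation}\label{eq:exc}
|T_w|_2|W|_2\leqslant|\bG^F|_2\qquad\text{for all }w.
\end{equation}
Indeed, for $\mathsf E_6^\eta(q)$ with $\eta q\equiv3\pmod4$ we have
$|\bG^F|_2=2^{4a+9}$ and $|T_w|_2\leqslant2^{4a+2}$. In all other cases
$|\bG^F|_2=2^{ar}|W|_2$ and $|T_w|_2\leqslant2^{ar}$, where $r$ is the rank.
The Weyl groups have the following data.
\[
\begin{array}{c|cccc}
&\mathsf F_4&\mathsf E_6^\pm&\mathsf E_7&\mathsf E_8\\\hline
|W|_2&2^7&2^7&2^{10}&2^{14}\\
k(W)&25&25&60&112\\
\text{bound for }\sum_w\delta(w)&50&51&240&448
\end{array}
\]
For the last row, note that $\delta(w)\leqslant4$ always, and that
$\delta(w)\leqslant2$ in types $\mathsf F_4$ and $\mathsf E_6^\pm$ except for
one class in type $\mathsf E_6^\pm$ with $\delta(w)=3$. By \eqref{eq:exc} we
get $\Theta<0.4$, so (G1) holds by Proposition~\ref{prop:cover}.

The root system of the centraliser of a semisimple element is given by a
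proper subdiagram of the extended Dynkin diagram. So it has at most one
component not of type $\mathsf A$. For such a component the number of
unipotent characters is less than twice the number of classes of maximal
tori, see \cite[\S\S13.8--13.9]{Car85}. By \eqref{eq:tau} and \eqref{eq:exc},
\[
\varepsilon(\bG^F)\leqslant2k(W)|\bG^F|_2/|W|_2.
\]
Let $d=|\bG^F:S|_2$, which is $2$ in type $\mathsf E_7$ and $1$ otherwise. No
character counted by $\varepsilon(\bG^F)$ is fixed by a non-trivial linear
character of odd order, so each has at most $d$ constituents on $S$.
Therefore $k(B_0(S))/|S|_2\leqslant2d^2k(W)/|W|_2<1/2$, and (G2) follows from
Lemma~\ref{lem:b}.
\end{proof}

\begin{pa}
By the classification of finite simple groups, Propositions~\ref{prop:easy},
\ref{prop:L2}, \ref{prop:ree}, \ref{prop:typeA}, \ref{prop:BCD}
and~\ref{prop:exc} show that every nonabelian finite simple group is good.
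Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C} now follow from
Propositions~\ref{prop:BC} and~\ref{prop:A}.
\end{pa}

\end{document}
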